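\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Sc{\mathrm{R}}
\def\p{\partial}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Convex curvature bounds under $C^0$ convergence]{Convex curvature lower bounds under $C^0$ and integral convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every convex, $O(n)$-invariant lower bound on the Riemann curvature tensor is preserved when $C^2$ metrics converge in $C^0$ to a $C^2$ metric. The bound need not be invariant under the Ricci flow, and it need not control the sectional or the Ricci curvature. It suffices that the sequence satisfies the bound up to an error which tends to zero in $L^p_{loc}$ for some $p>1$.
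\end{abstract}

\maketitle

\section{Introduction}

Curvature involves two derivatives of the metric, and yet some curvature inequalities survive uniform limits. Deciding which ones do is the first step towards giving them a meaning on spaces of low regularity. For the scalar curvature $\Sc$, the answer was found in \cite{Gromov}.

\begin{thm}[Gromov]
Let $g_i$ and $g_0$ be $C^2$ metrics on a manifold $M$ with $g_i\to g_0$ in $C^0_{loc}$. If $\kappa$ is continuous and $\Sc(g_i)\geq\kappa$ for every $i\geq1$, then $\Sc(g_0)\geq \kappa$.
\end{thm}

Bamler \cite{Bamler} reproved this by Ricci flow, and Burkhardt-Guim \cite{BG} extended his approach to continuous limits. Huang and Lee \cite{HL} showed that it is enough for $(\Sc(g_i)-\kappa)_-$ to tend to zero in $L^{n/2}_{loc}$. Quantitative versions and weaker modes of convergence are studied in \cite{MY1,Lee,MY2}.

Less is known about other curvatures. Sectional and Ricci lower bounds pass to the limit because they have synthetic descriptions, by triangle comparison and by optimal transport \cite{LV,Sturm}. Richard \cite{Richard} adapted Bamler's proof to nonnegative isotropic curvature and to some other conditions preserved by the Ricci flow; see also \cite{BCW}. Lebedeva and Petrunin \cite{LP} treated every convex invariant condition which implies a lower bound on \emph{sectional} curvature, even under noncollapsed Gromov--Hausdorff convergence. Many conditions in common use, such as lower bounds on intermediate Ricci or bi-Ricci curvature, fall under none of these results.

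We show that convexity is all that is needed. Let $\cA$ be the space of algebraic curvature tensors on $\R^n$ and let $I\in\cA$ be the curvature tensor of the unit sphere. By a \emph{curvature lower bound} we mean a nonempty closed convex $O(n)$-invariant set $\cC\subset\cA$ such that
$$\cC+tI\subset\cC\ \text{ for all } t\geq0,\qquad \inf_{S\in\cC}\Sc(S)>-\infty .$$
We regard $\Rm(g)$ as an element of $\cA$ by means of any $g$-orthonormal frame.

\begin{thm}\label{Main-1}
Let $M^n$, $n\geq3$, be a manifold, not necessarily compact. Let $\cC$ be a curvature lower bound and let $p>1$. Suppose that $C^2$ metrics $g_i$ converge in $C^0_{loc}$ to a $C^2$ metric $g_0$, and that
$$\int_\Omega \operatorname{dist}\big(\Rm(g_i),\cC\big)^p\,d\mu_{g_0}\to0$$
for every compact $\Omega\subset M$. Then $\Rm(g_0)\in\cC$ at every point of $M$.
\end{thm}

\begin{rem}
The main content is already in the case $\Rm(g_i)\in\cC$. The theorem covers lower bounds on the intermediate Ricci curvatures $\Ric_k$, on the bi-Ricci curvature and the $m$-intermediate curvatures of \cite{BHJ}, and on the sum of the $k$ smallest eigenvalues of the Ricci tensor or of the curvature operator of the first or second kind. It also covers the closed G\aa rding cones for the Schouten tensor, and pinching conditions such as $\Sc\geq c\,|\mathrm{Weyl}|$ with $c>0$.
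\end{rem}

Theorem~\ref{Main-1} follows from a semicontinuity statement, in which the bound may vary from point to point. For $P,S\in\cA$ put
$$F_P(S)=\min_{O\in O(n)}\la O\cdot P,S\ra .$$
For example, if $\la P,S\ra=\sum_{j=2}^{k+1}S_{1j1j}$, then $F_P$ is the minimum of $\Ric_k$.

\begin{thm}\label{Main-2}
Let $P\in\cA$ with $\Sc(P)>0$, and let $p>1$. Suppose that $C^2$ metrics $g_i$ on $M^n$, $n\geq 3$, converge in $C^0_{loc}$ to a $C^2$ metric $g_0$. If $F_P(\Rm(g_i))\geq\kappa_i$ and $\kappa_i\rightharpoonup\kappa$ weakly in $L^p_{loc}$, then $F_P(\Rm(g_0))\geq\kappa$ almost everywhere.
\end{thm}

\begin{rem}
The case $P=I$ contains Gromov's theorem and the $L^{n/2}$ theorem of \cite{HL}. Upper bounds are discussed in Remark~\ref{upper}.
\end{rem}

As in \cite{Bamler,HL}, we regularize by Ricci flow and look for a local estimate which is uniform in $i$. The difficulty is that the flow does not preserve $\cC$. The reaction term in the evolution of $\Rm$ is only bounded by $\e^2t^{-2}$, which is not integrable in time. We show that the diffusion of a convex function of $\Rm$ absorbs the reaction term, except where the relevant part of $\Rm$ is close to a fixed tensor times a positive solution of the heat equation. The second Bianchi identity severely restricts such profiles. Either they are built from functions of one variable, and the Li--Yau inequality controls them, or they have a special algebraic form on which the reaction term has a good sign.

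The idea that nearly sharp convexity along the heat flow forces such a profile is borrowed from Stolyarov's work on endpoint Sobolev inequalities \cite{Stolyarov}. We also use Tartar's Fourier argument from compensated compactness \cite{Tartar}, and a heat equation with a curvature potential in the spirit of \cite{BCW}.

\section{Ricci--DeTurck flow and conjugate weights}

We work on $\T^n=\R^n/8\mathbb{Z}^n$ and identify tensors on $\T^n$ with periodic tensors on $\R^n$. Euclidean derivatives are denoted by $\p$. The Ricci--DeTurck flow is
$$\p_tg=-2\Ric+\mathcal{L}_Wg,\qquad W^k=g^{ij}\Gamma_{ij}^k .$$
Its pullback by the flow of $-W$ is a Ricci flow. The next lemma is \cite[Theorem 4.3]{KL} together with \cite[Lemma 2]{Bamler}, applied to periodic data; see also \cite{Simon}.

\begin{lma}\label{flow}
For every $\e>0$ there is $\e'>0$ such that each $C^2$ metric $g_0$ on $\T^n$ with $|g_0-g_{euc}|\leq\e'$ is the initial value of a Ricci--DeTurck flow $g(t)$, $t\in[0,1]$, with the following properties.
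\begin{enumerate}
\item[(i)] The flow is smooth for $t>0$, and $g(t)\to g_0$ in $C^2$ as $t\to0$. It is smooth up to $t=0$ if $g_0$ is smooth.
\item[(ii)] $|\p^k(g(t)-g_{euc})|\leq\e t^{-k/2}$ for $0\leq k\leq10$.
\item[(iii)] If such initial metrics converge uniformly to $g_0$, then their flows converge smoothly to $g(t)$ for each $t\in(0,1)$.
\end{enumerate}
\end{lma}

A smooth Ricci--DeTurck flow on $\T^n\times[0,T]$, $T\leq1$, which satisfies (ii) will be called \emph{$\e$-flat}. We always assume that $\e$ is small, so that
$$t^{1/2}|W|+t|\Rm|+t^{3/2}|\nabla\Rm|\leq C(n)\e .$$
The heat operator of the Ricci flow and its conjugate become
$$\Box=\p_t-W\cdot\p-\Delta,\qquad \Box^*=-\p_t+W\cdot\p-\Delta+\Sc ,$$
and $\frac{d}{dt}\int fw\,d\mu_t=\int(w\Box f-f\Box^*w)\,d\mu_t$. We extend $\Box$ to tensors by Uhlenbeck's trick. If $F$ is a smooth $O(n)$-invariant function of a tensor $S$, then
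\begin{equation}\label{chain}
\Box F(S)=DF(S)\cdot\Box S-\sum_kD^2F(S)(\nabla_kS,\nabla_kS).
\end{equation}
By \cite{Hamilton}, $\Box\Rm=Q(\Rm)$, where $Q(S)=2(S^2+S^\#)$. We write $Q(\cdot,\cdot)$ for the associated symmetric bilinear map. If $S$ is diagonal in the basis $e_i\wedge e_j$ with eigenvalues $K_{ij}=S_{ijij}$, then so is $Q(S)$, and
\begin{equation}\label{Qdiag}
\tfrac12Q(S)_{ijij}=K_{ij}^2+\sum_{k\neq i,j}K_{ik}K_{jk}.
\end{equation}

We will integrate against the following weights. Let $\zeta:\T^n\to[0,1]$ and $V:\T^n\times[0,T]\to\R$ be smooth. Let $w>0$ solve
$$\Box^*w=Vw,\qquad w(\cdot,T)=1,$$
and put
$$\theta=\zeta^{16}+t^4,\qquad\omega=\theta w,\qquad \iint f=\int_0^T\!\!\int_{\T^n}f\,\omega\,d\mu_t\,dt .$$

\begin{lma}\label{weight}
Let $\Lambda>0$ and $q\geq2$. Suppose that the flow is $\e$-flat with $\e\leq\e(n,\Lambda,q)$, and that $t|V|+t^{3/2}|\nabla V|\leq\Lambda\e$. Then there are $C=C(n,\Lambda)$ and $K=K(n,\Lambda,q,\zeta)$ such that the following hold for $t\in(0,T]$.
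\begin{enumerate}
\item[(a)] $|\p\log\omega|\leq(C\e+KT^{1/4})t^{-1/2}$, and $\omega(x,t)\leq Cs^{-5}\omega(x,st)$ for $0<s\leq1$.
\item[(b)] If $f$ is smooth for $t>0$ and $|f|\leq1/t$, then
$$\Big|\frac d{dt}\int f\omega\,d\mu_t-\int(\Box f-Vf)\,\omega\,d\mu_t\Big|\leq Kt^{-3/4}\int|f|\,\omega\,d\mu_t+K.$$
\item[(c)] $\displaystyle\int|w(\cdot,0)-1|^q\zeta^{16}d\mu_0\leq K\sqrt T\Big(1+\iint(V^2+\Sc^2)\Big)$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $\mathcal H=\Box^*-\Sc$ and $\phi=\log w$. Then $\mathcal H\phi=|\nabla\phi|^2+V-\Sc$ and $\phi(\cdot,T)=0$. The maximum principle, applied backwards in time, gives
\begin{equation}\label{w-bound}
(t/T)^{C\e}\leq w\leq(T/t)^{C\e}.
\end{equation}
By the Bochner formula,
\begin{align*}
\mathcal H|\nabla\phi|^2&=-2|\nabla^2\phi|^2-4\Ric(\nabla\phi,\nabla\phi)+2\la\nabla\phi,\nabla|\nabla\phi|^2+\nabla(V-\Sc)\ra\\
&\leq2\la\nabla\phi,\nabla|\nabla\phi|^2\ra+\frac{|\nabla\phi|^2}{2t}+\frac{C\e^2}{t^2}.
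\end{align*}
Comparison with $2C\e^2/t$ yields $|\p\phi|\leq C_1\e t^{-1/2}$.

Next fix $(x,t)$ and consider, on $\R^n\times(0,t]$, the function
$$\underline\phi(y,\tau)=\phi(x,t)-C_1\e\big(1+|y-x|^2/t\big)^{1/2}-\log(t/\tau).$$
It lies below $\phi$ at $\tau=t$ and tends to $-\infty$ as $|y|\to\infty$. For small $\e$ we have $\mathcal H\underline\phi\leq-\frac1{2\tau}\leq\mathcal H\phi$. Hence $\underline\phi\leq\phi$, and so $w(x,t)\leq Cs^{-1}w(x,st)$.

We also have $\theta(x,t)\leq s^{-4}\theta(x,st)$, and Young's inequality gives
$$|\p\theta|\leq Kt^{-1/4}\theta,\qquad|\p^2\theta|\leq Kt^{-1/2}\theta .$$
This proves (a). It also shows that
$$|\Box^*\omega-V\omega|=|w\mathcal H\theta-2\la\nabla\theta,\nabla w\ra|\leq Kt^{-3/4}\omega+4t^3w,$$
which together with \eqref{w-bound} proves (b).

For (c), let $z=|w-1|^q$. By convexity and \eqref{w-bound},
$$\Box^*z\leq K(|V|+|\Sc|)(1+w)^q\leq K\sqrt T\,(V^2+\Sc^2)\,w+\frac K{\sqrt T}\Big(\frac Tt\Big)^{1/4},$$
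and $z|\Box\theta|\leq Kt^{-1/2}(T/t)^{1/4}$. Now integrate the identity $-\frac d{dt}\int z\theta\,d\mu_t=\int(\theta\Box^*z-z\Box\theta)\,d\mu_t$ over $[0,T]$ and use $z(\cdot,T)=0$.
\end{proof}

\section{Consequences of the second Bianchi identity}

Write $\cA=\R I\oplus\mathcal Z\oplus\mathcal W$ for the decomposition into scalar, traceless Ricci and Weyl parts, where $\mathcal W=0$ if $n=3$. The nonzero summands are irreducible and pairwise inequivalent under $O(n)$. An invariant subspace $\cV\supsetneq\R I$ is therefore one of the following:
\begin{enumerate}
\item[(I)] $\cV=\cA$;
\item[(II)] $\cV=\R I\oplus\mathcal Z$, with $n\geq4$;
\item[(III)] $\cV=\R I\oplus\mathcal W$, with $n\geq5$;
\item[(IV)] $\cV=\R I\oplus\mathcal W$, with $n=4$.
\end{enumerate}
We fix such a $\cV$ in this section and the next. Let $\pi:\cA\to\cV$ be the orthogonal projection. Functions on $\cV$ are extended to $\cA$ by composing with $\pi$. Let $E$ be the curvature tensor of $\mathbb S^2\times\R^{n-2}$, with $E_{1212}=1$.

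We call $\Phi:\cV\to\R$ \emph{admissible} if it is $O(n)$-invariant, positively homogeneous of degree one and smooth away from $0$, if $\Phi-\eta|\cdot|$ is convex for some $\eta>0$, and if
$$\Phi(I)<0,\qquad\Phi(E)\neq0,\qquad\Phi(-E)\neq0.$$
Every convex invariant positively homogeneous $\Phi_0$ with $\Phi_0(I)<0$ is a uniform limit of admissible functions on the unit sphere of $\cV$. Indeed, convolve $\Phi_0$ with a smooth approximate identity on $SO(\cV)$, average over $O(n)$, and add $\eta|\cdot|$ for a small $\eta>0$. The conditions on $\pm E$ exclude at most two values of $\eta$.

We fix an admissible $\Phi$. For $\pi S\neq0$ it satisfies
\begin{equation}\label{sublinear}
D\Phi(S)\cdot S=\Phi(S),\qquad D\Phi(S)\cdot S'\leq\Phi(S')\quad\text{for all }S'\in\cA.
\end{equation}

For $\xi\in\R^n$, $S\in\cA$ and $u:\R^n\to\cA$, set
$$(\xi\wedge S)_{ijklm}=\xi_iS_{jklm}+\xi_jS_{kilm}+\xi_kS_{ijlm},\qquad du=\sum_ke_k\wedge\p_ku.$$
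Thus $du=0$ is the linearized second Bianchi identity. In the first three cases we define a bilinear map $b(\xi,S)$.
\begin{itemize}
\item In case (I), $b(\xi,S)=\xi\wedge S$.
\item In case (II), $b(\xi,S)=\Ric(S)\xi-\frac12\Sc(S)\xi$.
\item In case (III), $b(\xi,S)$ is the restriction of $(\xi\wedge S)(x,y,z,x',y')$ to those $5$-tuples in which each of $x,y,z$ is orthogonal to both $x'$ and $y'$.
\end{itemize}
In each case $b(\xi,S)$ is a linear function of $\xi\wedge S$, and $b(\xi,S)=b(\xi,\pi S)$. We put
$$\Sigma=\{A\in\cV:\ \dim\ker b(\cdot,A)\geq2\}.$$
In case (IV), let $A^\pm$ be the self-dual and anti-self-dual Weyl parts of $A$. Here $\Sigma$ is defined as the set of $A\in\cV$ such that $A^+$ and $A^-$ have the same three eigenvalues, at least two of which coincide. In all cases $\Sigma$ is a closed invariant cone.

The first lemma says that, for plane waves lying over $\Sigma$, the reaction term points into $\{\Phi<0\}$.

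\begin{lma}\label{waves}
Let $S\in\cA\setminus\{0\}$ satisfy $\xi\wedge S=0$ for a unit vector $\xi$. Then $\pi S\neq0$. If moreover $\pi S\in\Sigma$ and $\Phi(S)=0$, then $D\Phi(S)\cdot Q(S)<0$.
\end{lma}

\begin{proof}
Take $e_1=\xi$. The hypothesis says that $S_{jklm}=0$ whenever $j,k\geq2$. So $S$ is determined by the symmetric form $h=S(\xi,\cdot,\xi,\cdot)$ on $\xi^\perp$. Let $e_2,\dots,e_n$ be an orthonormal eigenbasis of $h$, with eigenvalues $h_j$, and let $\tau=\operatorname{tr}h$. Then $S$ is diagonal, with $K_{1j}=h_j$ and $K_{jk}=0$ for $j,k\geq2$. By \eqref{Qdiag}, for distinct $j,k\geq2$,
\begin{equation}\label{Qwave}
\tfrac12Q(S)_{1j1j}=h_j^2,\qquad\tfrac12Q(S)_{jkjk}=h_jh_k.
\end{equation}
We also have $\Sc(S)=2\tau$ and
\begin{equation}\label{parts}
\begin{split}
\Ric(S)&=\operatorname{diag}(\tau,h_2,\dots,h_n),\\
\mathrm{Weyl}(S)_{1j1j}&=\frac{n-3}{n-2}\Big(h_j-\frac\tau{n-1}\Big).
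\end{split}
\end{equation}
Hence $\pi S\neq0$ in each case.

Now assume that $\pi S\in\Sigma$ and $\Phi(S)=0$. By admissibility, $S$ is not a multiple of $E$ in any orthonormal basis.

\emph{Case} (I). There is a unit vector $\nu\perp\xi$ with $\nu\wedge S=0$. Then $S$ is a multiple of $E$ in a basis starting with $\xi,\nu$. So this case does not occur.

\emph{Case} (II). By \eqref{parts} we may assume that $h_2=\tau$. Then $\sum_{j\geq3}h_j=0$, while $r=\sum_{j\geq3}h_j^2$ is positive.

We claim that $\tau>0$. Let $tI$ be the $O(n)$-average of $\pi S$. Jensen's inequality for $\Phi-\eta|\cdot|$ gives
$$0=\Phi(S)\geq\Phi(tI)+\eta\big(|\pi S|-|tI|\big).$$
Since $\Phi(-I)\geq-\Phi(I)>0$ and $\pi S\neq0$, this forces $t>0$, which is the claim.

The $O(n-2)$-average of $\pi S$ is $\tau\pi E$. Jensen's inequality gives $\Phi(E)\leq0$, and hence $\Phi(E)<0$. By \eqref{Qwave},
$$\Ric(Q(S))=2\tau\Ric(S)+2r\,e_1\otimes e_1 .$$
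The reflection exchanging $e_1$ and $e_2$ fixes $\pi S$, and therefore fixes $D\Phi(S)$. Averaging $\pi Q(S)$ with its image under this reflection gives $\pi(2\tau S+rE)$. By \eqref{sublinear}, $D\Phi(S)\cdot Q(S)\leq r\Phi(E)<0$.

\emph{Cases} (III) \emph{and} (IV). We first show that, after reordering,
\begin{equation}\label{hform}
(h_2,\dots,h_n)=(\alpha,\beta,\dots,\beta).
\end{equation}
When $n=4$, a Weyl tensor has equal sectional curvatures on complementary orthogonal planes. By \eqref{parts}, both $S^+$ and $S^-$ have the eigenvalues $\frac12(h_j-\frac\tau3)$, and \eqref{hform} follows from the definition of $\Sigma$.

When $n\geq5$, choose a unit vector $\nu\perp\xi$ with $b(\nu,S)=0$. Given orthonormal $y,z,y'\in\xi^\perp$, pick a unit vector $e\perp\xi,y,z,y'$ and evaluate $\nu\wedge S$ on $(\xi-e,y,z,\xi+e,y')$. The result is
$$\la\nu,z\ra\,h(y,y')=\la\nu,y\ra\,h(z,y').$$
Let $z,z'\in\{\xi,\nu\}^\perp$ be orthonormal. The choice $y=\nu$, $y'=z'$ gives $h(z,z')=0$. The choice $y=(\nu-z')/\sqrt2$, $y'=(\nu+z')/\sqrt2$ then gives $h(z,\nu)=0$. This proves \eqref{hform}.

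Here $\beta\neq0$, since $S$ is not a multiple of $E$. By \eqref{Qwave}, the diagonal tensor $\frac12Q(S)-\alpha S$ has eigenvalues $s_i+s_j$, where
$$s_1=-s_2=\tfrac12\beta^2-\alpha\beta,\qquad s_j=\tfrac12\beta^2\quad(j\geq3).$$
So its Weyl part vanishes and its scalar curvature is $(n-1)(n-2)\beta^2$. Therefore $\frac12\pi Q(S)=\alpha\pi S+\frac{n-2}n\beta^2I$. The conclusion follows from \eqref{sublinear} and $\Phi(I)<0$.
\end{proof}

The second lemma deals with the directions outside $\Sigma$.

\begin{lma}\label{separate}
Let $u:\R^n\to\cA$ be smooth, with $du=0$ and $\pi u=\varphi A$ for a function $\varphi$ and a fixed $A\in\cV\setminus\Sigma$. Then in suitable orthonormal coordinates $\varphi(x)=\sum_j\varphi_j(x_j)$.
\end{lma}

\begin{proof}
In cases (I)--(III), $du=0$ implies $b(\p\varphi,A)=0$. So $\p\varphi$ stays in a fixed line, and $\varphi$ depends on one variable.

In case (IV), write $u$ as the sum of $\varphi(A^++A^-)$ and the Kulkarni--Nomizu product of its Schouten tensor $B$ with $g_{euc}$. The contracted Bianchi identity says that $\operatorname{div}B=d\operatorname{tr}B$. Let $\epsilon_{ijrs}$ be the volume form and sum over repeated indices. From $du=0$ we get $\epsilon_{ijrs}\p_i\p_ku_{rskl}=0$. The contribution of $B$ to this expression is
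$$2\epsilon_{ijrl}\p_i\p_kB_{rk}-2\epsilon_{ijrk}\p_i\p_kB_{rl}=0 .$$
Hence the Hessian $H$ of $\varphi$ satisfies
\begin{equation}\label{Hess}
(A^+-A^-)_{ijkl}H_{ik}=0.
\end{equation}

Diagonalize $A^\pm=\frac12\sum_{r=1}^3\lambda_r^\pm J_r^\pm\otimes J^\pm_r$. Here $\sum_r\lambda_r^\pm=0$, each triple $J^\pm_1,J^\pm_2,J^\pm_3$ consists of anticommuting orthogonal complex structures, and every $J_r^+$ commutes with every $J_s^-$. The identity and the nine products $J_r^+J_s^-$ form a basis of the symmetric matrices. As a linear map of $H$, the left side of \eqref{Hess} kills the identity and multiplies $J_r^+J_s^-$ by $\lambda_r^+-\lambda_s^-$. So $H$ takes values in the span of the identity and of those $J_r^+J_s^-$ for which $(r,s)$ lies in
$$Z=\{(r,s):\lambda_r^+=\lambda_s^-\}.$$

Suppose that two pairs in $Z$ differ in both entries. Since the traces vanish, $A^+$ and $A^-$ then have the same eigenvalues. These are simple because $A\notin\Sigma$. So $Z$ is the graph of a permutation, and the corresponding three products commute. Thus $H$ is diagonal in a fixed orthonormal basis.

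Otherwise all pairs in $Z$ have the same first entry, or all have the same second entry. Then $H$ commutes with a fixed orthogonal complex structure $J$. The symmetric tensor $\Theta=\p^3\varphi$ therefore satisfies
$$\Theta(Jx,y,z)=-\Theta(x,Jy,z)=\Theta(x,y,Jz)=-\Theta(Jx,y,z).$$
So $H$ is constant, and again it is diagonal in a fixed orthonormal basis.
\end{proof}

\section{Estimates at a single scale}

In this section $C$ denotes constants depending only on $n$ and $\Phi$. Choose an invariant function $G\geq0$ on $\cV$ which is positively homogeneous of degree two, is smooth away from $0$, and vanishes exactly on $\Sigma$. To obtain one, average over $O(n)$ a smooth nonnegative function on the unit sphere with the required zero set. Note that $G$ is $C^{1,1}$.

We will use Widder's theorem \cite{Aronson}: a nonnegative solution of the heat equation on $\R^n\times(0,1)$ satisfies $\varphi(\cdot,t)=e^{(t-s)\Delta}\varphi(\cdot,s)$ for $0<s<t<1$. We begin with the linearized problem.

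\begin{prop}\label{linear}
There are $a,c_0,C>0$, depending only on $n$ and $\Phi$, with the following property. Let $u:\R^n\times(0,1]\to\cA$ be a smooth solution of $\p_tu=\Delta u$ and $du=0$, and let $\chi\in C_c^\infty(\R^n)$. All integrals below are taken at $t=1$.
\begin{enumerate}
\item[(i)] If $\pi u$ is constant, then $\int\chi^2|\p u|^2\leq C\int|\p\chi|^2|u|^2$.
\item[(ii)] If $\pi u=\varphi A$, with $\varphi>0$ and $A$ a fixed unit vector, then
$$\int\chi^2\big(\cN_0+c_0|\p u|^2\big)\leq C\int|\p\chi|^2|u|^2,$$
where
$$\cN_0=2\sum_kD\Phi(A)\cdot Q(\p_ku)-na\Phi(A)^2\varphi^2-aG(A)\big(\varphi^2-2|\p\varphi|^2\big).$$
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Lemma~\ref{waves}, $|S|\leq C|\xi\wedge S|$ for $S\in\ker\pi$ and $|\xi|=1$. Apply Plancherel's theorem to $\psi=\chi(u-\pi u)$. It gives $\int|\p\psi|^2\leq C\int|d\psi|^2\leq C\int|\p\chi|^2|u|^2$, and (i) follows.

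(ii) Put $\rho=\Phi^2+G$. Consider the compact set of triples of unit vectors $(A,\xi,S)\in\cV\times\R^n\times\cA$ with $\pi S\in\R A$. Suppose that $\rho(A)|\pi S|^2+|\xi\wedge S|^2$ vanishes at such a triple. By Lemma~\ref{waves}, $\pi S=rA$ with $r\neq0$, so $A\in\Sigma$ and $\Phi(A)=0$. The same lemma, applied to $S/r$, gives $D\Phi(A)\cdot Q(S)<0$. By compactness and homogeneity, there are $a,c_0>0$ such that
$$2D\Phi(A)\cdot Q(S)+2c_0|S|^2-a\rho(A)|\pi S|^2\leq a|\xi\wedge S|^2$$
whenever $|A|=|\xi|=1$ and $\pi S\in\R A$.

Apply this to the real and imaginary parts of the Fourier transform of $\psi=\chi u$. By Plancherel's theorem,
$$\sum_k\int\Big(2D\Phi(A)\cdot Q(\p_k\psi)+2c_0|\p_k\psi|^2-a\rho(A)|\pi\p_k\psi|^2\Big)\leq a\int|\p\chi\wedge u|^2 .$$
Expanding $\p\psi$ and absorbing the cross terms, we obtain
\begin{equation}\label{garding}
\begin{split}
&\int\chi^2\Big(2\sum_kD\Phi(A)\cdot Q(\p_ku)+c_0|\p u|^2\Big)\\
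&\qquad\leq a\big(\Phi(A)^2+G(A)\big)\int\chi^2|\p\varphi|^2+C\int|\p\chi|^2|u|^2.
\end{split}
\end{equation}

Next we claim that at $t=1$
\begin{equation}\label{LY}
\varphi\Delta\varphi-|\p\varphi|^2\geq-\tfrac m2\varphi^2,
\end{equation}
where $m=n$ in general and $m=1$ if $A\notin\Sigma$. For $m=n$ this is the Euclidean Li--Yau inequality \cite{LY}. It follows from Widder's theorem and the Cauchy--Schwarz inequality.

If $A\notin\Sigma$, fix $0<s<t<1$. By Lemma~\ref{separate}, $\varphi(\cdot,s)$ is a sum of functions of one variable each. Since $\varphi>0$, we can make them all nonnegative by redistributing constants. Discard those which vanish identically. Widder's theorem gives $\varphi(x,t)=\sum_jf_j(x_j)$, where $f_j>0$ and, by the one-dimensional Li--Yau inequality,
$$f_j''\geq\frac{(f_j')^2}{f_j}-\frac{f_j}{2(t-s)}\geq\frac{(f_j')^2}{\varphi}-\frac{f_j}{2(t-s)} .$$
Summing over $j$ and letting $s\to0$, $t\to1$ proves the claim.

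Multiply \eqref{LY} by $\chi^2$, integrate by parts and use Young's inequality. This gives
$$3\int\chi^2|\p\varphi|^2\leq m\int\chi^2\varphi^2+4\int|\p\chi|^2\varphi^2 .$$
Up to the error $4\int|\p\chi|^2\varphi^2$, the integral $\int\chi^2|\p\varphi|^2$ is thus bounded by $n\int\chi^2\varphi^2$. If $G(A)\neq0$, it is also bounded by $\int\chi^2(\varphi^2-2|\p\varphi|^2)$, up to the same error. Inserting these two bounds in \eqref{garding} proves (ii).
\end{proof}

To transfer this to the flow, we smooth $\Phi$ and $G$ at the origin. For $\lambda>0$ let $\varrho_\lambda$ be a standard radial mollifier of radius $\lambda$ on $\cV$, and set
$$\la v\ra=(|v|^2+\lambda^2)^{1/2},\quad\Phi_\lambda=(\Phi-\eta|\cdot|)*\varrho_\lambda+\eta\la\cdot\ra,\quad G_\lambda=G*\varrho_\lambda.$$
These functions are smooth and invariant, and they are homogeneous in $(v,\lambda)$. The function $\Phi_\lambda-\eta\la\cdot\ra$ is convex, and
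\begin{gather*}
|\Phi_\lambda-\Phi|\leq C\lambda,\qquad|D\Phi_\lambda|+|D^2G_\lambda|\leq C,\\
0\leq G_\lambda(v)\leq C\la v\ra^2,\qquad|DG_\lambda(v)|\leq C\la v\ra.
\end{gather*}
As $\lambda\to0$, $\Phi_\lambda\to\Phi$ and $G_\lambda\to G$ in $C^2_{loc}(\cV\setminus\{0\})$.

Consider an $\e$-flat flow on $[0,T]$ and assume that $\lambda T\leq\e$. We work with the corrected curvature
$$v=\pi\big(\Rm-tQ(\Rm)\big).$$
It satisfies $|v|\leq C|\Rm|$, $|\nabla v|\leq C|\nabla\Rm|$ and
\begin{equation}\label{v-eq}
\Box v=2t\sum_k\pi Q(\nabla_k\Rm)-2t\,\pi Q\big(\Rm,Q(\Rm)\big).
\end{equation}
Define
\begin{align*}
e&=t|\nabla\Rm|^2+|\Rm|^2+\lambda^2,\\
\cD&=\sum_k\big(D^2\la\cdot\ra\big)(v)(\nabla_kv,\nabla_kv)\geq0,\\
\cN&=2t\sum_kD\Phi_\lambda(v)\cdot Q(\nabla_k\Rm)-na\Phi_\lambda(v)^2\\
&\qquad-aG_\lambda(v)+at\sum_kD^2G_\lambda(v)(\nabla_kv,\nabla_kv).
\end{align*}
Then, using \eqref{chain} for the last inequality,
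\begin{equation}\label{crude}
|\cN|+|\Box v|\leq Ce,\qquad\cN\leq Ct|\nabla\Rm|^2,\qquad\big|\Box\la v\ra+\cD\big|\leq Ce.
\end{equation}

Fix $\chi\in C_c^\infty(B_1)$ with $\int\chi^2=1$. For $L\geq1$ let $\chi_L(y)=L^{-n/2}\chi(y/L)$, and introduce two averages:
\begin{align*}
[f](x,t)&=\int_{\R^n}f(x+\sqrt t\,y,t)\,\chi_L(y)^2\,dy,\\
\{f\}(x,t)&=\int_0^1\!\!\int_{\R^n}f(x+\sqrt t\,y,st)\,s^6L^{-n}e^{-|y|/L}\,dy\,ds.
\end{align*}

\begin{prop}\label{onescale}
For every $\delta>0$ there are $L\geq1$ and $\e_1>0$ such that, if $\e\leq\e_1$ and $0<\lambda T\leq\e$, then every $\e$-flat flow satisfies
$$\big[\cN+c_0t|\nabla\Rm|^2\big]\leq\delta\big\{|\Rm|^2+\lambda^2+\cD\big\}\quad\text{on }\T^n\times(0,T].$$
\end{prop}

\begin{proof}
Fix $L$, to be chosen at the end. Suppose that the inequality fails along a sequence of $\e_j$-flat flows $g_j$, with parameters $\lambda_j$ and $\e_j\to0$. Both sides scale in the same way under parabolic rescaling, if $\lambda$ is scaled like curvature. We may therefore assume that the flows are defined on $\R^n\times[0,1]$, that $\lambda_j\leq\e_j$, and that the inequality fails at $(0,1)$. Put
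$$m_j^2=\big\{|\Rm_j|^2+\lambda_j^2\big\}(0,1),\qquad u_j=\Rm_j/m_j .$$
Then $0<m_j\leq C\e_j$. After passing to a subsequence, $\lambda_j/m_j\to\bar\lambda\in[0,\infty)$.

The $u_j$ are bounded in $L^2$ on compact subsets of $\R^n\times(0,1]$. In coordinates they solve linear systems
$$\p_tu_j=g_j^{kl}\p_k\p_lu_j+B_j*\p u_j+B_j'*u_j .$$
By $\e_j$-flatness, $g_j-g_{euc}$, $B_j$ and $B_j'$ tend to zero locally uniformly, together with their spatial derivatives up to order eight. By interior parabolic estimates, a subsequence of $u_j$ converges, locally uniformly on $\R^n\times(0,1]$ and with its first spatial derivatives, to a solution $u$ of the heat equation. The second Bianchi identity gives $du=0$, and Fatou's lemma gives $\{|u|^2\}(0,1)\leq1$. Since $m_j\to0$, we have $v_j/m_j\to\pi u$ in the same sense.

In particular $e_j=O(m_j^2)$ on compact sets. By \eqref{crude} and the failure of the inequality, $\{\cD_j\}(0,1)=O(m_j^2)$. Using \eqref{crude} again, we see that $\Box\la v_j\ra/m_j\to0$ in $L^1_{loc}$. So the vector-valued function $U=(\pi u,\bar\lambda)$ and its norm $\varphi=|U|$ both solve the heat equation. For $\varphi$ this holds first in the sense of distributions, and hence classically.

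By Widder's theorem, either $\varphi\equiv0$ or $\varphi>0$ on $\R^n\times(0,1]$. In the second case
$$0=(\p_t-\Delta)|U|=-\varphi\,\big|\p(U/\varphi)\big|^2 .$$
So $U/\varphi$ is constant in space, and then also in time by the heat equation. If $\bar\lambda>0$, this makes $\varphi$ constant. We are left with two possibilities.
\begin{enumerate}
\item[(i)] $\pi u$ is constant.
\item[(ii)] $\bar\lambda=0$ and $\pi u=\varphi A$, with $\varphi>0$ and $A$ a fixed unit vector.
\end{enumerate}
In case (i) we use the bound $\cN_j\leq C|\nabla\Rm_j|^2$ at $t=1$. In case (ii), homogeneity shows that $\cN_j/m_j^2\to\cN_0$ locally uniformly at $t=1$. In both cases, Proposition~\ref{linear} and the interior estimate for the heat equation give
\begin{align*}
\delta&\leq\limsup_{j\to\infty}m_j^{-2}\big[\cN_j+c_0|\nabla\Rm_j|^2\big](0,1)\leq C\int|\p\chi_L|^2|u(\cdot,1)|^2\\
&\leq CL^{-n-2}\int_{1/2}^1\int_{B_{L+1}}|u|^2\leq CL^{-2}.
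\end{align*}
Here $C$ does not depend on $L$, so this is a contradiction if $L$ was chosen large enough.
\end{proof}

\section{Local $L^p$-estimate}

We now sum Proposition~\ref{onescale} over all points and scales. The result plays the role of \cite[Proposition 3.1]{HL}. From here on we also allow $\cV=\R I$, in which case \emph{admissible} means that $\Phi$ is a negative multiple of $\Sc$.

\begin{prop}\label{main-estimate}
Let $\Phi$ be admissible and let $1<p\leq2$. There is $\e=\e(n,\Phi,p)>0$ with the following property. For every smooth $\zeta:\T^n\to[0,1]$ and every $\sigma>0$ there are $K,T_0>0$ such that, if $g(t)$, $t\in[0,T]$, is an $\e$-flat flow with $T\leq T_0$ and
$$\Phi(\Rm_{g(0)})+\sigma|\pi\Rm_{g(0)}|\leq f\quad\text{a.e. on }\{\zeta>0\}$$
for some $f\in L^p$, then
\begin{align*}
\int\Phi(\Rm_{g(T)})\,\zeta^{16}d\mu_T&\leq\int f\zeta^{16}d\mu_0\\
&\quad+KT^{\frac{p-1}4}\Big(1+\sup|\Rm_{g(T)}|^2+\int|f|^p\zeta^{16}d\mu_0\Big).
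\end{align*}
\end{prop}

\begin{proof}
Constants $c,C$ depend only on $n$ and $\Phi$. Constants $K$ may also depend on $p$ and $\zeta$. We write $\gamma$ for any quantity of the form $C\e+KT^{1/4}$. It can be made as small as we wish by choosing first $\e$ and then $T_0$.

Assume first that $\cV\neq\R I$. Take $\lambda=T$, with $T^2\leq\e$, and
$$V=na\,\Phi_\lambda(v),\qquad q=\frac p{p-1}.$$
Lemma~\ref{weight} applies with $\Lambda=C$. Put $X=\iint t|\nabla\Rm|^2$ and $B=1+\sup|\Rm_{g(T)}|^2$. All integrals below are finite, since the flow is smooth up to $t=0$.

\medskip
\emph{Step 1.} We have
$$(\Box-V)(t|\Rm|^2)\geq(1-C\e)|\Rm|^2-2t|\nabla\Rm|^2 .$$
Integrating Lemma~\ref{weight}(b) for the function $t|\Rm|^2$ gives $(1-\gamma)\iint|\Rm|^2\leq2X+KTB$. Also $\iint\lambda^2\leq KT$ by \eqref{w-bound}. For $\gamma\leq\frac13$ we get
\begin{equation}\label{step1}
\iint e\leq4X+KTB .
\end{equation}

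\emph{Step 2.} Let $\delta>0$, take $L$ and $\e_1$ from Proposition~\ref{onescale}, and assume that $\e\leq\e_1$ and $L\gamma\leq\frac12$. The density $\tilde\omega=\omega\sqrt{\det g}$ also satisfies Lemma~\ref{weight}(a). Hence
$$e^{-\gamma|y|}\leq\frac{\tilde\omega(x+\sqrt t\,y,t)}{\tilde\omega(x,t)}\leq e^{\gamma|y|},\qquad\tilde\omega(x,t)\leq Cs^{-5}e^{\gamma|y|}\,\tilde\omega(x+\sqrt t\,y,st).$$
By Fubini's theorem, for any continuous function $h$,
$$\Big|\iint[h]-\iint h\Big|\leq2L\gamma\iint|h|,\qquad\iint\{|h|\}\leq C\iint|h| .$$
In the second inequality, the factor $s^6$ cancels $s^{-5}$ and the Jacobian of $t\mapsto st$. Its constant does not depend on $L$. Integrating Proposition~\ref{onescale} and using \eqref{crude}, we obtain
\begin{equation}\label{step2}
\iint\cN+c_0X\leq C(\delta+L\gamma)\iint e+C\delta\iint\cD .
\end{equation}

\emph{Step 3.} Let $\beta(t)=K_1(T^{1/4}-t^{1/4})$, with $K_1$ to be fixed, and consider
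$$\cF=\Phi_\lambda(v)-at\,G_\lambda(v)+\beta(t)\la v\ra .$$
We will take $T_0$ so small that $\beta\leq\frac12$. Then $|\cF|\leq C\la v\ra\leq1/t$. By \eqref{chain}, \eqref{v-eq}, \eqref{crude} and the convexity of $\Phi_\lambda-\eta\la\cdot\ra$,
\begin{align*}
\Box\Phi_\lambda(v)&\leq2t\sum_kD\Phi_\lambda(v)\cdot Q(\nabla_k\Rm)-\eta\cD+C\e e,\\
\Box\big(tG_\lambda(v)\big)&\geq G_\lambda(v)-t\sum_kD^2G_\lambda(v)(\nabla_kv,\nabla_kv)-C\e e,\\
\Box\big(\beta\la v\ra\big)&\leq-\tfrac14K_1t^{-3/4}\la v\ra+C\beta e,\\
-V\cF&\leq-na\Phi_\lambda(v)^2+C(\e+\beta)e .
\end{align*}
Together these give
$$\Box\cF-V\cF\leq\cN-\eta\cD+C(\e+\beta)e-\tfrac14K_1t^{-3/4}\la v\ra .$$
Fix $K_1$ so large that the last term absorbs the error $Kt^{-3/4}|\cF|$ in Lemma~\ref{weight}(b). Integrating in time and using \eqref{step2}, we find
$$\int\cF\omega\,d\mu_t\,\Big|_{t=0}^{t=T}\leq-c_0X-(\eta-C\delta)\iint\cD+C(\delta+L\gamma)\iint e+KT .$$
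Now choose $\delta$ with $C\delta\leq\min\{\eta,c_0/16\}$. This determines $L$ and $\e_1$. Then choose $\e$, and finally $T_0$, so that $CL\gamma\leq c_0/16$. By \eqref{step1}, the right side is at most $-\frac{c_0}8\iint e+KTB$.

At $t=T$ we have $w=1$, so $\cF\omega\geq\Phi(\Rm)\zeta^{16}-CTB$. At $t=0$ we have $v=\pi\Rm$, so $\cF\leq f+CT$ on $\{\zeta>0\}$ once $T_0$ is small in terms of $\sigma$. Since $V^2+\Sc^2\leq Ce$, we arrive at
\begin{equation}\label{step3}
\begin{split}
&\int\Phi(\Rm_{g(T)})\,\zeta^{16}d\mu_T+c\iint(V^2+\Sc^2)\\
&\qquad\leq\int(f+CT)\,w(\cdot,0)\,\zeta^{16}d\mu_0+KTB .
\end{split}
\end{equation}

If $\cV=\R I$, we may normalize $\Phi=-\Sc$. Take $V=0$ and $\cF=-\Sc+\beta(\Sc^2+T^2)^{1/2}$. Since $\Box\Sc=2|\Ric|^2$ and $\beta\leq\frac12$,
$$\Box\cF\leq-\tfrac1n\Sc^2-\tfrac14K_1t^{-3/4}(\Sc^2+T^2)^{1/2}.$$
In this case \eqref{step3} follows directly from Lemma~\ref{weight}(b).

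\medskip
\emph{Step 4.} It remains to remove the weight from \eqref{step3}. By Young's inequality,
$$(f+CT)\big(w(\cdot,0)-1\big)\leq T^{\frac{p-1}4}|f+CT|^p+T^{-\frac14}|w(\cdot,0)-1|^q .$$
By Lemma~\ref{weight}(c), the integral of the last term against $\zeta^{16}d\mu_0$ is at most $KT^{1/4}\big(1+\iint(V^2+\Sc^2)\big)$. For small $T_0$, the double integral is absorbed by the left side of \eqref{step3}. The proposition follows.
\end{proof}

The two theorems now follow by the limiting argument of \cite{Bamler}.

\begin{proof}[Proof of Theorem~\ref{Main-2}]
We may assume that $p\leq2$. The statement is local, so we replace $M$ by a relatively compact coordinate ball. By approximating $g_i$ in $C^2$ and lowering $\kappa_i$ by $1/i$, we may assume that $g_i$ is smooth for $i\geq1$. After passing to a subsequence, $|\kappa_i|$ converges weakly in $L^p$ to some $\bar\kappa$.

We first choose $\Phi$. Let $\cV$ be the span of the $O(n)$-orbit of $P$. It contains the average $\bar P$ of the orbit, which is a positive multiple of $I$. Put
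$$\ell=-F_P,\qquad \ell_+=\max\{\ell,0\},\qquad s=\la\bar P,\cdot\ra.$$
These functions are invariant, convex and positively homogeneous, and they factor through $\pi$. A mean is at least the minimum, so $s\geq-\ell$ and $s+2\ell_+\geq|\ell|$. If $s+2\ell_+$ vanishes at $S$, then $O\mapsto\la O\cdot P,S\ra$ has both minimum and mean zero, and so $\pi S=0$. By homogeneity there is $c_P>0$ with
$$c_P|\pi S|\leq s(S)+2\ell_+(S)\qquad\text{for all }S\in\cA .$$
Fix $\delta>0$ and let $\sigma=c_P\delta/2$. Since $(\ell-\delta s)(I)<0$, there is an admissible $\Phi$ with $|\Phi-(\ell-\delta s)|\leq\sigma|\pi\,\cdot\,|$. Then $\Phi+\sigma|\pi\,\cdot\,|\leq\ell+2\delta\ell_+$. The hypothesis $\ell(\Rm(g_i))\leq-\kappa_i$ therefore gives
\begin{equation}\label{initial}
\Phi(\Rm(g_i))+\sigma|\pi\Rm(g_i)|\leq f_i:=-\kappa_i+2\delta|\kappa_i| .
\end{equation}

We claim that
\begin{equation}\label{goal}
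\Phi(\Rm(g_0))\leq-\kappa+2\delta\bar\kappa\quad\text{a.e. on }M.
\end{equation}
Take $\e$ from Proposition~\ref{main-estimate} and the corresponding $\e'$ from Lemma~\ref{flow}. Let $x_0\in M$. Both \eqref{initial} and \eqref{goal} are unchanged if we rescale all the metrics by one constant and rescale $\kappa_i,\kappa,\bar\kappa$ like curvature. We may thus assume that there are coordinates centred at $x_0$ and covering $\bar B_3$ in which $|g_0-g_{euc}|\leq\e'/2$.

Choose a cutoff $0\leq\psi\leq1$ which is supported in $B_3$ and equals $1$ on $B_2$. For $i\geq0$, the metrics $\tilde g_i=\psi g_i+(1-\psi)g_{euc}$ are defined on $\T^n$, and $\tilde g_i\to\tilde g_0$ uniformly. For $i=0$ and for large $i$, let $\tilde g_i(t)$ be the flows given by Lemma~\ref{flow}.

Let $\zeta:\T^n\to[0,1]$ be smooth and supported in $B_1$. For large $i$, Proposition~\ref{main-estimate} applies to $\tilde g_i(t)$ and $f_i$, with $K$ and $T_0$ independent of $i$. Fix a small $T$ and let $i\to\infty$. The $f_i$ are bounded in $L^p$ and converge weakly, the initial volume densities converge uniformly, and $\tilde g_i(T)\to\tilde g_0(T)$ smoothly. Hence
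\begin{align*}
\int\Phi(\Rm_{\tilde g_0(T)})\,\zeta^{16}d\mu_{\tilde g_0(T)}&\leq\int(-\kappa+2\delta\bar\kappa)\,\zeta^{16}d\mu_{g_0}\\
&\quad+K'T^{\frac{p-1}4}\big(1+\sup|\Rm_{\tilde g_0(T)}|^2\big),
\end{align*}
with $K'$ independent of $T$. As $T\to0$ we have $\tilde g_0(T)\to\tilde g_0$ in $C^2$, so
$$\int\big(\Phi(\Rm(g_0))+\kappa-2\delta\bar\kappa\big)\,\zeta^{16}d\mu_{g_0}\leq0 .$$
Since $\zeta$ and $x_0$ are arbitrary, this proves \eqref{goal}.

Finally let $\delta\to0$ along a sequence. Then $\Phi\to-F_P$, and \eqref{goal} becomes $F_P(\Rm(g_0))\geq\kappa$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main-1}]
Suppose that $S_0=\Rm(g_0)(x_0)\notin\cC$. By the separation theorem, there is $P\in\cA$ with
$$\la P,S_0\ra<\kappa:=\inf_{S\in\cC}\la P,S\ra .$$
Since $\cC+tI\subset\cC$ for $t\geq0$, we have $\Sc(P)\geq0$. Since $\Sc$ is bounded below on $\cC$, the strict inequality survives if we add a small positive multiple of $I$ to $P$. So we may assume that $\Sc(P)>0$. The invariance of $\cC$ gives
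$$F_P(\Rm(g_i))\geq\kappa-|P|\operatorname{dist}(\Rm(g_i),\cC),$$
and the right side converges to $\kappa$ in $L^p_{loc}$. By Theorem~\ref{Main-2} and continuity, $F_P(\Rm(g_0))\geq\kappa$ everywhere. This contradicts $F_P(S_0)\leq\la P,S_0\ra<\kappa$.
\end{proof}

\begin{rem}\label{upper}
The sign of $\Phi(I)$ was used only in the scalar case and in cases (II)--(IV) of Lemma~\ref{waves}. Some use of it is unavoidable, because scalar curvature upper bounds do not pass to $C^0$ limits \cite{Lohkamp2}. When the orbit of $P$ spans $\cA$, however, the proof also works for $\Sc(P)<0$. It then applies to upper bounds on $\Ric_k$ for $k\leq n-2$, and on $\Ric$ for $n=3$. The last statement is compatible with the Gromov--Hausdorff density of negative Ricci curvature \cite[Theorem 3]{Lohkamp1}. It is not compatible with the three-dimensional case of the $C^0$ density of negative Ricci curvature that is usually quoted from \cite{Lohkamp2}. We have not examined that construction. Theorems~\ref{Main-1} and \ref{Main-2} concern lower bounds only.
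\end{rem}

\begin{thebibliography}{99}

\bibitem{Aronson} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa (3) 22 (1968).

\bibitem{Bamler} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

\bibitem{BHJ} S. Brendle, S. Hirsch and F. Johne, \emph{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).

\bibitem{Gromov} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

\bibitem{Hamilton} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

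\bibitem{HL} Y. Huang and M.-C. Lee, \emph{Scalar curvature lower bound under integral convergence}, arXiv:2111.05079.

\bibitem{KL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{LP} N. Lebedeva and A. Petrunin, \emph{Curvature tensor of smoothable Alexandrov spaces}, arXiv:2202.13420.

\bibitem{Lee} M.-C. Lee, \emph{Quantification of scalar curvature under $C^0$ convergence using smoothing}, arXiv:2604.17759.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{Lohkamp1} J. Lohkamp, \emph{Negatively Ricci curved manifolds}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{Lohkamp2} J. Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. 142 (1995).

\bibitem{LV} J. Lott and C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).

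\bibitem{MY1} L. Mazurowski and X. Yao, \emph{Quantification of $C^0$ convergence in dimension three}, arXiv:2604.14087.

\bibitem{MY2} L. Mazurowski and X. Yao, \emph{Scalar curvature lower bounds and convergence in measure}, arXiv:2609.34141.

\bibitem{Richard} T. Richard, \emph{Stability of nonnegative isotropic curvature under continuous deformations of the metric}, arXiv:1801.08303.

\bibitem{Simon} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\bibitem{Stolyarov} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. 213 (2022).

\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces I}, Acta Math. 196 (2006).

\bibitem{Tartar} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, Heriot--Watt Symposium IV, Pitman, 1979.

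\end{thebibliography}

\end{document}
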